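# A Kirby theorem for high-dimensional contact surgery and antisurgery

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a complete set of moves for surgery diagrams of closed contact manifolds of dimension $2n-1\ge5$. Two diagrams of the same contact manifold are related by isotopies, handle slides, births and cancelling pairs exactly when a class in the complex cobordism group $\Omega^U_{2n}$ vanishes, and every class occurs. Consequently $p(n)$ further blow-up moves are necessary and sufficient, where $p(n)$ is the number of partitions of $n$. We prove a parallel result for diagrams whose antisurgeries are all Legendrian. For Legendrian links in $S^5$, the only obstruction is the signed number of components.

## 1. Introduction

Attaching a Weinstein handle changes a contact manifold by surgery along an isotropic sphere. The reverse operation is *antisurgery*. In the critical case it is what happens to the boundary of a Weinstein domain when a Lagrangian disk is carved out, but it makes sense whether or not such a disk exists. Every closed contact manifold can be reached from the standard sphere by these two operations. This is due to Ding and Geiges [DG1] in dimension three and to Conway and Etnyre [CoE] in general.

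Diagrams recording such operations are a basic tool for explicit work in high dimensions. Casals and Murphy [CM] described their handle slides in the front projection. Lazarev [La] used them to construct maximal contact structures. Datta, Lazarev, Mohanakumar and Wu [DLMW] gave an algorithm that computes the effect of antisurgery on a Weinstein presentation, and used it to draw $P$-loose Legendrians. These works rely on the same short list of moves: isotopies, handle slides, births of handles, and cancellation of a surgery against an antisurgery. It is natural to ask what this list is missing.

For smooth three-manifolds the corresponding question is answered by Kirby's theorem [Ki], and by Fenn and Rourke [FR] over a general base. For contact three-manifolds, moves were developed in [DG2], and a contact version of Kirby's theorem was recently obtained by Kegel, Stenhede and Vértesi [KSV]. We know of no completeness result in higher dimensions. There, a contact manifold can have many Weinstein fillings with unrelated Floer theory, and each pair of fillings is potentially a new relation between diagrams.

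In this paper we determine all the relations in every dimension at least five. Beyond the standard moves, they are governed by complex cobordism.

### 1.1. Main results

Throughout, $n\ge3$, and contact manifolds are closed, cooriented and of dimension $2n-1$. A *diagram* $\mathcal D$ is a finite sequence of surgeries and antisurgeries that starts from the empty manifold. We write $Y(\mathcal D)$ for its outcome. The *standard moves* are the four listed in Section 2.2. A sequence of them induces a contactomorphism between the outcomes, well defined up to isotopy.

Every diagram begins with a $0$-handle, which creates the standard sphere $S$. Let $\beta$ be any diagram whose outcome is identified with $S$. A *blow-up along $\beta$* replaces the initial $0$-handle by $\beta$, and a *blow-down* is the inverse move.

**Theorem 1.1.** *There are diagrams $\beta_1,\dots,\beta_{p(n)}$ of the standard sphere with the following property. Two diagrams of connected contact manifolds have contactomorphic outcomes if and only if they are related by standard moves, together with blow-ups and blow-downs along the $\beta_i$. No smaller collection of blow-ups suffices. Moreover, the sequence of moves can be chosen to induce any given contactomorphism.*

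This follows from a more precise statement. The handles of a diagram assemble into a stably complex $2n$-manifold $V(\mathcal D)$ with boundary $Y(\mathcal D)$, called its *trace*. A contactomorphism $\varphi:Y(\mathcal D_1)\to Y(\mathcal D_2)$ therefore defines a class
$$
\delta(\mathcal D_1,\mathcal D_2;\varphi)=\big[V(\mathcal D_2)\cup_\varphi -V(\mathcal D_1)\big]\in\Omega^U_{2n}.
$$

**Theorem 1.2.** *Let $\varphi:Y(\mathcal D_1)\to Y(\mathcal D_2)$ be a contactomorphism of connected contact manifolds. There is a sequence of standard moves from $\mathcal D_1$ to $\mathcal D_2$ inducing $\varphi$ if and only if $\delta(\mathcal D_1,\mathcal D_2;\varphi)=0$. For a fixed $\mathcal D_1$, every element of $\Omega^U_{2n}$ occurs as $\delta(\mathcal D_1,\mathcal D_2;\varphi)$ for some $\mathcal D_2$ and $\varphi$.*

Equivalently, the fundamental group of the category of $2n$-dimensional Weinstein cobordisms is $\Omega^U_{2n}$.

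The diagrams in [CM, DLMW] use antisurgery only along Legendrian spheres. We call such diagrams *Legendrian*. They can be drawn as Legendrian links, with coefficients $\pm1$, in the boundary of a subcritical domain. If we want to stay within this class, the obstruction lies in a bordism group that remembers the low-dimensional topology of the outcome $Y$. Let $B_Y\to BU(n)$ be the Moore–Postnikov stage of $Y\to BU(n)$ for which $Y\to B_Y$ is $(n-1)$-connected. The class $\delta$ lifts to a class $\delta_Y\in\Omega_{2n}(B_Y)$; see Section 2.4.

**Theorem 1.3.** *Let $\mathcal D_1,\mathcal D_2$ be Legendrian diagrams, and let $\varphi$ identify their outcomes with a connected contact manifold $Y$. There is a sequence of standard moves through Legendrian diagrams that induces $\varphi$ if and only if $\delta_Y(\mathcal D_1,\mathcal D_2;\varphi)=0$. For a fixed $\mathcal D_1$, every element of $\Omega_{2n}(B_Y)$ occurs.*

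A *surgery link* is a link of parametrized Legendrian spheres in $S$ with coefficients $\pm1$.

**Corollary 1.4.** *For each $n\ge3$ there are finitely many surgery links with the following property. Two surgery links have contactomorphic outcomes if and only if they are related by standard moves through Legendrian diagrams, together with addition or removal of split copies of these links.*

*In $S^5$ one such link suffices. Two surgery links in $S^5$ with contactomorphic outcomes are related by standard moves alone if and only if they have the same value of*
$$
w=\#\{(-1)\text{-components}\}-\#\{(+1)\text{-components}\}.
$$

The proofs have a geometric part and a topological part. The geometric part is Proposition 3.4: two Weinstein fillings of a contact manifold that agree formally, relative to the boundary, are related by standard moves. We insert a cancelling pair whose antisurgery makes every level overtwisted, so that the flexible h-principle applies. That h-principle does not control the positive boundary, and so it leaves behind an unknown contactomorphism. A second cancelling pair removes it. The topological part reduces the vanishing of $\delta$ to this situation.

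Several ingredients are borrowed. Running an overtwisted ball through a cobordism is the vertical connected sum of Casals, Murphy and Presas [CMP]. Combining two cobordisms by making their attaching spheres disjoint is the basic construction of [La]. Bowden, Crowley and Stipsicz [BCS] introduced the groups $\Omega_*(B_Y)$ into the study of Stein fillings. The stable classification we use is the version of Kreck's theorem [Kr] due to Galatius and Randal-Williams [GRW].

Our blow-up diagrams are produced by h-principles, and we do not draw their fronts. Example 4.2 gives an explicit algebraic model for the five-dimensional relation.

### 1.2. Structure of the paper

Section 2 fixes the definitions of diagrams and moves, and states the results that we use. Section 3 constructs the moves needed in the proofs. Section 4 proves the main theorems, and ends with examples and questions.

## 2. Background

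### 2.1. Contact surgery and Weinstein cobordisms

A Weinstein handle of index $k\le n$ is attached along a parametrized isotropic sphere $S^{k-1}\subset Y_-$ with a framing of its conformal symplectic normal bundle. It gives a cobordism $H:Y_-\to Y_+$. Passing from $Y_-$ to $Y_+$ is *surgery*. Passing from $Y_+$ to $Y_-$ is *antisurgery* along the belt sphere. For $k=n$ both spheres are Legendrian, and the operations are contact $(-1)$- and $(+1)$-surgery. We call a cobordism *critical* if all its handles have index $n$.

Let $\mathcal W$ be the following category. Its objects are contact manifolds, including the empty one. A morphism $Y_-\to Y_+$ is a Weinstein cobordism $W$ with contactomorphisms $\partial_\pm W\cong Y_\pm$, taken up to diffeomorphism and Weinstein homotopy. During a homotopy the boundary identifications vary continuously. We compose from right to left.

A contactomorphism defines a morphism through its cylinder, and isotopic contactomorphisms define the same morphism. A loop $\xi_t$ of contact structures has a *monodromy* $\psi$, given by Gray's theorem and well defined up to contact isotopy. Suppose that a Weinstein homotopy from $W_1$ to $W_2$ fixes the contact structure on $\partial_-$ and induces the loop $\xi_t$ on $\partial_+$. Then
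$$
W_2=\psi\,W_1\quad\text{in }\mathcal W. \tag{2.1}
$$

### 2.2. Diagrams and moves

The standard moves on a diagram are the following.

- **(M1) Isotopy.** Move the sphere of one step by a contact isotopy of the manifold in which it lies.
- **(M2) Exchange.** Two consecutive steps determine two spheres in the contact manifold between them. If these are disjoint, perform the steps in the opposite order.
- **(M3) Birth and death.** Insert or delete two surgeries of indices $k$ and $k+1$ whose handles are in cancelling position.
- **(M4) Cancellation.** Insert or delete a step followed by its reverse.

Each move identifies the old and new outcomes of the steps involved, and later steps are transported by this identification.

When a Legendrian diagram is drawn as a single link, (M1) and (M2) become isotopies and the handle slides of [CM]. A slide occurs when one sphere crosses the dual sphere of another surgery. Move (M4) becomes the usual pair of Reeb-parallel spheres with opposite coefficients.

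Let $\widehat{\mathcal W}$ be obtained from $\mathcal W$ by inverting all morphisms, and let $\widehat{\mathcal W}_L$ be obtained by inverting only the critical cobordisms. A diagram is a word in handles and their inverses, so it defines a morphism $\emptyset\to Y(\mathcal D)$ in $\widehat{\mathcal W}$. A Legendrian diagram defines one in $\widehat{\mathcal W}_L$.

A generic Weinstein homotopy has finitely many births, deaths and crossings of critical values. Between these it is described by isotopies of attaching spheres [CE, Chapter 12]. Thus equality in $\mathcal W$ is generated by (M1)–(M3) applied to surgeries. Localization adds exactly the relations (M4). The instances of (M1) and (M2) involving antisurgeries follow by multiplying with inverses. Hence:

> Standard moves from $\mathcal D_1$ to $\mathcal D_2$ inducing $\varphi$ exist if and only if $\varphi\,\mathcal D_1=\mathcal D_2$ in $\widehat{\mathcal W}$. For moves through Legendrian diagrams, the same holds with $\widehat{\mathcal W}_L$.

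We use this language from now on.

### 2.3. Loose, flexible and overtwisted structures

A Weinstein cobordism is *flexible* if it splits into elementary cobordisms whose Legendrian attaching links are loose in the sense of Murphy [Mu].

**Theorem 2.1** (Cieliebak–Eliashberg [CE, Theorems 13.1, 14.3, 14.5]). *Let $W$ be a compact manifold of dimension $2n\ge6$.*

*(a) Suppose that $W$ has a handle decomposition with all indices at most $n$. Then every almost complex structure on $W$ is homotopic to one compatible with a Weinstein structure having these handles.*

*(b) Suppose that $W$ is a cobordism with two flexible Weinstein structures that agree near $\partial_-W$. Let $J_t$ be a path joining compatible almost complex structures, fixed near $\partial_-W$. Then there is a Weinstein homotopy between the two structures, fixed near $\partial_-W$ up to scaling, whose path of almost complex structures is homotopic to $J_t$ with fixed endpoints.*

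**Theorem 2.2.** *The following hold in dimension at least five.*

*(a) [CMP, Theorem 1.1] Antisurgery along a loose Legendrian sphere gives an overtwisted contact manifold. The ambient manifold need not be closed.*

*(b) [MNPS, CMP] A Legendrian with overtwisted complement in a connected contact manifold is loose.*

*(c) [BEM, Theorem 1.2] On a connected manifold, fix an overtwisted disk with its contact germ. The contact structures extending this germ include into the almost contact structures extending it by a weak homotopy equivalence.*

Fix once and for all a Legendrian sphere $o$ that is loose in a Darboux ball $U$. Given an embedding $U\subset Y$, write $Y^o$ for the antisurgery along $o$. Write
$$
O_Y:Y^o\to Y
$$
for the critical handle that undoes it. The manifold $Y^o$ is obtained by replacing $U$ with a fixed piece $U^o$, which is overtwisted by Theorem 2.2(a).

Suppose that the Liouville flow of a cobordism $W:Y_-\to Y_+$ carries a copy of $U$ in $Y_-$ identically to a copy in $Y_+$. We can replace the resulting tube $U\times[0,1]$ by $U^o\times[0,1]$, and obtain $W^o:Y_-^o\to Y_+^o$. The exchange move gives
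$$
W\,O_{Y_-}=O_{Y_+}W^o\quad\text{in }\mathcal W. \tag{2.2}
$$
This applies in particular to a contactomorphism that is the identity on $U$.

### 2.4. Bordism and stable classification

A contact manifold $(Y,\xi)$ carries the rank $n$ complex bundle $\mathbb C\oplus\xi\cong\mathbb R\oplus TY$. It is the restriction of the tangent bundle of any adjacent Weinstein cobordism.

Let $\theta:B\to BU(n)$ be a fibration with $B$ connected. A *$\theta$-structure* on a rank $n$ complex bundle is a lift of its classifying map to $B$. Let $\Omega_{2n}(B)$ be the bordism group of closed $2n$-manifolds equipped with a map to $B$ and a stable isomorphism between the tangent bundle and the pulled-back bundle. By Pontryagin–Thom, this is $\pi_0$ of the spectrum $MT\theta$. Since $BU(n)\to BU$ is $(2n+1)$-connected,
$$
\Omega_{2n}(BU(n))=\Omega^U_{2n}.
$$
This group is free abelian of rank $p(n)$, and its elements are detected by Chern numbers [St].

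Call $\theta$ *short* if its fibers have no homotopy in degrees $\ge n-1$. The identity of $BU(n)$ is short, and so is $B_Y\to BU(n)$. For short $\theta$, obstruction theory gives the following.

> **(E)** If $Z$ is obtained from $Y$ by attaching cells of dimension at least $n$, then a $\theta$-structure on $E|_Y$ extends over $Z$, uniquely up to homotopy, for every rank $n$ complex bundle $E\to Z$.

The trace $V(\mathcal D)$ is formed by gluing the handle cobordisms in order, reversing the orientation of those used for antisurgeries. Their complex tangent bundles glue to a rank $n$ bundle that is stably isomorphic to $TV(\mathcal D)$. This defines $\delta$.

For a Legendrian diagram, all handles of $V(\mathcal D)$ have index at most $n$. Hence $V(\mathcal D)$ is obtained from $Y$ by attaching cells of dimension at least $n$. By (E) it has a canonical $B_Y$-structure, and this defines $\delta_Y$.

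**Lemma 2.3.** *Standard moves do not change $\delta$. Standard moves through Legendrian diagrams do not change $\delta_Y$.*

*Proof.* Moves (M1)–(M3) change the trace by a diffeomorphism and a homotopy of its structure. Move (M4) inserts the double of a handle cobordism $H$. This double is bordant to a cylinder through $H\times[0,1]$, and the complex bundle extends over the bordism. If $H$ has index $n$, the bordism is obtained from the old trace by attaching one $n$-cell, so (E) applies. ∎

Next we state the stable classification. Let $Q$ be $S^n\times S^n$ minus an open disk, with a framing that is admissible in the sense of [GRW]. The framing gives $Q$ a $\theta$-structure for every $\theta$.

Let $P$ be a closed connected $(2n-1)$-manifold with a $\theta$-structure on $\mathbb R\oplus TP$. Let $K_g:P\to P_g$ be the boundary connected sum of $P\times[0,1]$ with $g$ copies of $Q$. Let $\mathcal N_g$ be the set of compact almost complex manifolds $X$ with $\theta$-structure and boundary $P_g$ for which $X\to B$ is $n$-connected. These are taken up to diffeomorphism and homotopy of structure, both relative to the boundary.

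**Theorem 2.4** (Galatius–Randal-Williams [GRW, Theorem 1.5], on path components). *Suppose that $X_0\in\mathcal N_0$. Then $X\mapsto[X\cup-(X_0\cup K_g)]$ defines a bijection*
$$
\operatorname{colim}_g\mathcal N_g\longrightarrow\Omega_{2n}(B).
$$

By Theorem 2.1(a), $Q$ has a Weinstein structure in its formal class, with one $0$-handle and two $n$-handles. So if $P$ is contact, we may take $K_g$ to be a critical Weinstein cobordism.

## 3. Constructions of moves

### 3.1. From diagrams to fillings

We first reduce the comparison of diagrams to the comparison of Weinstein fillings.

**Lemma 3.1.** *Let $\mathcal D_1,\mathcal D_2$ be diagrams with outcome $Y$. There are a Weinstein cobordism $C:Y\to Y'$ and Weinstein fillings $X_1,X_2$ of $Y'$ such that*
$$
\mathcal D_i=C^{-1}X_i\quad\text{in }\widehat{\mathcal W}.
$$
*If both diagrams are Legendrian, then $C$ can be taken critical and the equalities hold in $\widehat{\mathcal W}_L$.*

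*Proof.* Let $H_1,H_2$ be two handles attached to the same contact manifold. Their attaching spheres have dimension at most $n-1$, so after a small isotopy they are disjoint. Attaching both, in either order, gives
$$
H_2'H_1=H_1'H_2,
$$
where $H_i'$ has the same index as $H_i$. Thus $H_2H_1^{-1}=(H_1')^{-1}H_2'$. Repeating this moves all antisurgeries to the end of a diagram, and gives $\mathcal D_i=C_i^{-1}X_i'$.

Now apply the same construction, one pair of handles at a time, to the cobordisms $C_1$ and $C_2$. Both start at $Y$, so we obtain $C_2'C_1=C_1'C_2=:C$. Put $X_1=C_2'X_1'$ and $X_2=C_1'X_2'$. All indices are preserved, which proves the last assertion. ∎

We may enlarge $C$, $X_1$ and $X_2$ simultaneously by attaching handles to $Y'$. The next lemma shows that this gives enough freedom; compare [BCS].

**Lemma 3.2.** *Let $Y$ be a contact manifold with a $\theta$-structure.*

*(a) For $1\le k\le n$, every map $(D^k,S^{k-1})\to(B,Y)$ is homotopic to the core of a Weinstein $k$-handle with a $\theta$-structure extending that of $Y$.*

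*(b) If $Y$ is nonempty, there is a Weinstein cobordism $Y\to Y'$ for which $Y'\to BU(n)$ is $(n-1)$-connected.*

*Proof.* (a) The given map determines $f:S^{k-1}\to Y$ and a trivialization of $\mathbb C\oplus f^*\xi$. Using $\mathbb R\oplus TS^{k-1}=\mathbb R^k$, view the trivialization as an isomorphism
$$
\mathbb C\oplus\big((TS^{k-1}\otimes\mathbb C)\oplus\mathbb C^{n-k}\big)\longrightarrow\mathbb C\oplus f^*\xi .
$$
Since $k-1<2n-1$, it can be homotoped to preserve the first summand, and hence to the form $\mathrm{id}\oplus A$.

The map $A$ is a formal isotropic immersion together with a framing of its conformal symplectic normal bundle. Gromov's h-principle for isotropic immersions [EM] makes it genuine. A generic perturbation makes it an embedding, because $2(k-1)<2n-1$. The handle attached along this sphere induces the given trivialization. Lifting the homotopy through $\theta$ supplies the required $\theta$-structure.

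(b) Use (a) with $B=BU(n)$. Finitely many $1$- and $2$-handles make the cobordism $W$ connected and simply connected. From then on the first nonzero group $\pi_k(BU(n),W)$ is finitely generated.

The pair $(W,\partial_+W)$ is $(n-1)$-connected, as for every Weinstein cobordism. So for $k\le n-1$ the generators are represented by disks with boundary in $\partial_+W$, and (a) kills them. After finitely many steps $W\to BU(n)$ is $(n-1)$-connected, and hence so is $\partial_+W\to BU(n)$. ∎

### 3.2. Moves through overtwisted manifolds

A formally trivial contactomorphism need not be isotopic to the identity. Nevertheless, it is induced by a loop of standard moves.

**Lemma 3.3.** *Let $\xi_t$ be a loop of contact structures on a connected manifold $Y$, and suppose that it is null-homotopic through almost contact structures. Then its monodromy $\psi$ equals the identity in $\widehat{\mathcal W}_L$.*

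*Proof.* We first make the loop and its null-homotopy constant on a Darboux ball. Write the null-homotopy as $\eta_{s,t}$ for $(s,t)\in[0,1]^2$, where $\eta_{0,t}=\xi_t$ and $\eta_{s,t}=\xi_0$ on the other three sides of the square.

Fix $y\in Y$. The square retracts onto those three sides, so we can choose bases of $T_yY$ that are adapted to $\eta_{s,t}$ and constant on the three sides. Choose diffeomorphisms $g_{s,t}$ that fix $y$, equal the identity on the three sides, and carry the constant basis to the chosen one. Then $g_{s,t}^*\eta_{s,t}$ is constant at $y$.

Next apply Moser's argument near $y$ to the linear interpolation between suitably normalized contact forms. It gives a further null-homotopic loop of diffeomorphisms, after which the contact structures are constant near $y$. The null-homotopy is constant at $y$, so it too can be made constant near $y$.

These changes only homotope $\xi_t$ among loops of contact structures, so they preserve the isotopy class of $\psi$. We may therefore assume that everything is constant on a copy of $U$. In particular, $\psi$ is the identity there.

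Replace $U$ by $U^o$. We obtain a loop of contact structures on $Y^o$ with monodromy $\psi^o$, together with a formal null-homotopy. Both are constant on $U^o$, which contains an overtwisted disk. By Theorem 2.2(c), this loop is null-homotopic through contact structures. Thus $\psi^o$ is contact isotopic to the identity. By (2.2),
$$
\psi\,O_Y=O_Y\,\psi^o=O_Y\quad\text{in }\mathcal W.
$$
Since $O_Y$ is critical, it is invertible in $\widehat{\mathcal W}_L$, and the lemma follows. ∎

**Proposition 3.4.** *Let $X_1,X_2$ be Weinstein fillings of a connected contact manifold $Y$. Suppose there is a diffeomorphism $\Phi:X_1\to X_2$, equal to the identity on $Y$, such that $\Phi^*J_2$ is homotopic to $J_1$ relative to the boundary. Then $X_1=X_2$ in $\widehat{\mathcal W}_L$.*

*Proof.* After cancelling $0$-handles against $1$-handles, write
$$
X_i=W_iH^0,
$$
where $H^0:\emptyset\to S$ is the standard ball and $W_i:S\to Y$ has no $0$-handles.

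Choose a point of $Y$ outside the unstable manifolds of the critical points of both $W_i$. A small Darboux ball $U$ around it flows backwards through each $W_i$ to $S$. Any two contact embeddings of a sufficiently small ball into $S$ are related by a contact isotopy. So after a Weinstein homotopy we may assume that the two resulting embeddings $U\subset S$ agree.

Let $A_i\subset X_i$ be the union of the $0$-handle, the tube $U\times[0,1]$, and a thin collar of $Y$, with corners smoothed. The Liouville flows identify $A_1$ with $A_2$. We choose the compatible almost complex structures so that they agree under this identification.

Each $A_i$ is a regular neighborhood of the union of $Y$ and an arc with one endpoint on $Y$. It is therefore itself a collar of $Y$. By uniqueness of collars, we can isotope $\Phi$ relative to $Y$ so that it restricts to the identification $A_1\cong A_2$. Since $A_1$ deformation retracts to $Y$, the homotopy from $J_1$ to $\Phi^*J_2$ can then be made constant on $A_1$.

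Remove the $0$-handles and replace both tubes by $U^o\times[0,1]$. The diffeomorphism and the homotopy pass to the cobordisms
$$
W_1^o,\ W_2^o:S^o\longrightarrow Y^o.
$$
They show that these cobordisms have the same almost complex type, relative to both boundary components.

Every attaching link of $W_i^o$ is disjoint from the overtwisted piece $U^o$ in its level. By Theorem 2.2(b), each Legendrian component is loose in the complement of the others. So both cobordisms are flexible.

Theorem 2.1(b) now gives a Weinstein homotopy between them that fixes the contact structure on $S^o$. On $Y^o$ it induces a loop of contact structures. This loop is formally null-homotopic, because the prescribed path of almost complex structures is constant along $Y^o$. Let $\psi$ be its monodromy. By (2.1) and Lemma 3.3,
$$
W_2^o=\psi\,W_1^o=W_1^o\quad\text{in }\widehat{\mathcal W}_L.
$$
Finally, (2.2) gives
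$$
X_2=O_Y\,W_2^o\,O_S^{-1}H^0=O_Y\,W_1^o\,O_S^{-1}H^0=X_1
$$
in $\widehat{\mathcal W}_L$. ∎

**Remark 3.5.** However complicated the fillings are, this proof never has more than two antisurgeries present at once. One makes the handles flexible, and the other removes the monodromy.

## 4. Completeness of the moves

### 4.1. Proofs of the main theorems

Theorems 1.2 and 1.3 both follow from the next statement.

**Proposition 4.1.** *Let $\theta:B\to BU(n)$ be short. Let $Y$ be a connected contact manifold with a $\theta$-structure for which $Y\to B$ is $(n-1)$-connected, and let $X_1$ be a Weinstein filling of $Y$. Give fillings and traces the $\theta$-structures provided by (E).*

*(a) If $X_2$ is a Weinstein filling of $Y$ with $[X_2\cup-X_1]=0$ in $\Omega_{2n}(B)$, then $X_1=X_2$ in $\widehat{\mathcal W}_L$.*

*(b) For every $a\in\Omega_{2n}(B)$, there is a Legendrian diagram $\mathcal D$ of $Y$ with $[V(\mathcal D)\cup-X_1]=a$.*

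*Proof.* Up to weak equivalence, $B$ is obtained from $Y$ by attaching cells of dimension at least $n$. Choose a finite subcomplex $B_0\supset Y$ containing the image of $X_1$. In case (a), we also require it to contain the images of $X_2$ and of a null-bordism of $X_2\cup-X_1$. In case (b), we require that $a$ come from a class $a_0\in\Omega_{2n}(B_0)$. Replace $B_0\to BU(n)$ by a fibration and work with the corresponding structures.

By Lemma 3.2(a), the finitely many $n$-cells of $(B_0,Y)$ are represented by Weinstein handles. We may take their attaching spheres to be disjoint. They form a critical cobordism $C:Y\to P$ for which $C\to B_0$ is $n$-connected.

The filling $CX_i$ is obtained from $C$ by attaching cells of dimension at least $n$. Hence $C\to CX_i$ is $(n-1)$-connected. As the composite $C\to CX_i\to B_0$ is $n$-connected, so is $CX_i\to B_0$. Thus Theorem 2.4 applies with $X_0=CX_1$.

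(a) We have $[CX_2\cup-CX_1]=[X_2\cup-X_1]=0$ in $\Omega_{2n}(B_0)$. By the injectivity in Theorem 2.4, for some $g$ the fillings $K_gCX_1$ and $K_gCX_2$ are diffeomorphic relative to the boundary, with almost complex structures homotopic relative to the boundary. Proposition 3.4 shows that they are equal in $\widehat{\mathcal W}_L$. The cobordism $K_gC$ is critical, so it can be cancelled.

(b) Let $\xi_1$ be the contact structure on $P_g$. By the surjectivity in Theorem 2.4, for some $g$ there is an almost complex manifold $X$ with boundary $P_g$ such that $X\to B_0$ is $n$-connected and
$$
[X\cup-K_gCX_1]=a_0.
$$
The map $P_g\to B_0$ is $(n-1)$-connected, so the pair $(X,P_g)$ is $(n-1)$-connected. Since $n-1\le2n-4$, Wall's theorem [Wa, Theorem 3] shows that $X$ can be built from its boundary using only handles of index at least $n$. Turning this decomposition upside down gives one with all indices at most $n$.

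By Theorem 2.1(a), $X$ has a Weinstein structure in its formal class. Its contact boundary $(P_g,\xi_2)$ comes with a path $\eta_t$ of almost contact structures from $\xi_2$ to $\xi_1$. As in the proof of Lemma 3.3, after an isotopy we may assume that $\eta_t$ is constant on a copy of $U$.

Replace $U$ by $U^o$. By Theorem 2.2(c), the resulting path is homotopic, with fixed endpoints, to a path of contact structures. Gray's theorem then gives a contactomorphism
$$
f:(P_g,\xi_2)^o\longrightarrow(P_g,\xi_1)^o.
$$
Consider the Legendrian diagram
$$
\mathcal D=(K_gC)^{-1}\,O_{(P_g,\xi_1)}\;f\;O_{(P_g,\xi_2)}^{-1}\,X. \tag{4.1}
$$
In its trace, the two copies of the handle $O$ are joined by a cylinder whose formal structure is constant over $U^o$. They therefore cancel up to bordism, as in Lemma 2.3. What remains is $X$, followed by the cylinder carrying $\eta_t$, followed by $-K_gC$. Hence $[V(\mathcal D)\cup-X_1]=a$. ∎

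*Proof of Theorem 1.2.* The vanishing of $\delta$ is necessary by Lemma 2.3.

For the converse, identify the two outcomes by $\varphi$. Lemma 3.1 gives $\mathcal D_i=C^{-1}X_i$ with $C:Y\to Y'$. By Lemma 3.2(b), we may enlarge $C$ and the $X_i$ so that $Y'\to BU(n)$ is $(n-1)$-connected. Lemma 2.3 gives
$$
\delta(\mathcal D_1,\mathcal D_2;\varphi)=[X_2\cup-X_1].
$$
If this vanishes, Proposition 4.1(a) with $B=BU(n)$ shows that $X_1=X_2$, and hence $\mathcal D_1=\mathcal D_2$, in $\widehat{\mathcal W}$.

To realize a class $a$, write $\mathcal D_1=C^{-1}X_1$ as above. Let $\mathcal D$ be the diagram of $Y'$ given by Proposition 4.1(b), and take $\mathcal D_2=C^{-1}\mathcal D$. ∎

*Proof of Theorem 1.3.* Necessity is again Lemma 2.3. Lemma 3.1 now gives $\mathcal D_i=C^{-1}X_i$ in $\widehat{\mathcal W}_L$, with $C:Y\to Y'$ critical.

By (E), the $B_Y$-structure extends over $C$, and then over each $X_i$. Both inclusions $Y\subset C$ and $Y'\subset C$ are $(n-1)$-connected, so $Y'\to B_Y$ is $(n-1)$-connected. Moreover $\delta_Y=[X_2\cup-X_1]$. The two remaining assertions follow from Proposition 4.1 with $B=B_Y$, exactly as in the previous proof. ∎

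*Proof of Theorem 1.1.* For a diagram $\beta$ of the standard sphere, put $[\beta]=\delta(H^0,\beta)$.

We first check that this class does not depend on the identification of $Y(\beta)$ with $S$. Changing the identification adds the class of the mapping torus of a contactomorphism of $S$. This mapping torus has no cohomology in degrees $2,\dots,2n-2$, so its only possibly nonzero Chern number is $c_n$. Its complex bundle is its tangent bundle, so $c_n$ is its Euler characteristic, which is zero.

By Theorem 1.2 we can choose $\beta_1,\dots,\beta_{p(n)}$ whose classes form a basis of $\Omega^U_{2n}$. Blowing up $\mathcal D_2$ along $\beta_i$ adds $[\beta_i]$ to $\delta(\mathcal D_1,\mathcal D_2;\varphi)$, and blowing up $\mathcal D_1$ subtracts it. After finitely many blow-ups $\delta$ vanishes, and Theorem 1.2 supplies standard moves inducing $\varphi$. Conversely, all the moves preserve the outcome.

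Finally, suppose that some collection of blow-ups connects all diagrams of $S$. Standard moves preserve $[\beta]$, and every class occurs. So the classes of the blow-ups generate $\Omega^U_{2n}\cong\mathbb Z^{p(n)}$, and there are at least $p(n)$ of them. ∎

*Proof of Corollary 1.4.* The trace of a surgery link is $(n-1)$-connected. So its boundary $Y$ is $(n-2)$-connected, and $\pi_{n-1}Y\to\pi_{n-1}BU(n)$ is zero. Thus $B_Y$ is the $(n-1)$-connected cover $B$ of $BU(n)$, independently of $Y$. The group $\Omega_{2n}(B)$ is finitely generated because $B$ has finite type.

Apply Proposition 4.1(b) to $Y=S$ and $X_1=H^0$. The manifold $X$ in that proof is now $(n-1)$-connected with simply connected boundary. By Smale's theorem [Sm], it can be built from one $0$-handle and $n$-handles. So (4.1) is a surgery link. Choose such a link for each member of a finite generating set of $\Omega_{2n}(B)$. Blowing up along one of them amounts to adding a split copy, so the first assertion follows from Theorem 1.3.

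For any diagram, put
$$
e(\mathcal D)=\sum_{\text{surgeries}}(-1)^{\text{index}}-\sum_{\text{antisurgeries}}(-1)^{\text{index}}.
$$
The Liouville fields of the handles glue to a section of the complex bundle over the trace. Counting its zeros gives
$$
c_n\big(\delta(\mathcal D_1,\mathcal D_2;\varphi)\big)=e(\mathcal D_2)-e(\mathcal D_1). \tag{4.2}
$$

When $n=3$, we have $B=BSU(3)$ and $\Omega_6(B)=\Omega_6^{SU}$. This group is infinite cyclic, generated by $S^6$ with $c_3=2$ [St]. So one blow-up suffices. For a surgery link in $S^5$ we have $e=1-w$. By (4.2), $\delta_Y$ vanishes exactly when the two values of $w$ agree. ∎

### 4.2. Explicit examples

**Example 4.2** (The five-dimensional relation). The threefold $\mathbb P^1\times\mathbb P^1\times\mathbb P^1$ and the flag variety of $\mathbb C^3$ both contain the del Pezzo surface of degree six as a hyperplane section. In both cases the normal bundle is anticanonical. The complements $X_1,X_2$ are therefore Weinstein fillings of the same simply connected circle bundle $Y$. This pair underlies Oba's relation between four and six Dehn twists [Ob].

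The Euler characteristics of the fillings are $8-6=2$ and $6-6=0$. Both have $c_1=0$, and $H^1(Y)=0$, so $c_1$ vanishes on $X_2\cup-X_1$. By (4.2), their difference class is $\pm[S^6]$. Thus no sequence of standard moves turns one filling into the other. Their difference generates the group $\Omega_6^{SU}$ that appears in Corollary 1.4.

**Example 4.3** (Relations between fillings). Apply Lemma 3.1 to $H^0$ and $\beta_i$. It produces two Weinstein fillings of a single contact manifold whose difference class is $[\beta_i]$. Hence each blow-up can be replaced by the substitution of one Weinstein domain for another with the same boundary. Conversely, Theorem 1.2 says that any two Weinstein fillings of a connected contact manifold are related by standard moves as soon as their union has vanishing Chern numbers. Their Fukaya categories play no role.

**Example 4.4** (Contactomorphisms). Take $\mathcal D_1=\mathcal D_2=\mathcal D$. Then $\delta(\mathcal D,\mathcal D;\varphi)$ is, up to sign, the class of the mapping torus of $\varphi$. So a contactomorphism is induced by a loop of standard moves on $\mathcal D$ exactly when its mapping torus has vanishing Chern numbers. In particular, this holds for every contactomorphism of the standard sphere.

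**Example 4.5** (Legendrians in diagrams). The moves in Theorem 1.1 induce a prescribed contactomorphism, so they can carry additional objects along. Suppose that two diagrams, each containing an extra Legendrian, present contactomorphic pairs. Then they are related by the same moves together with isotopies and slides of the extra Legendrian. For instance, the diagram of a $P$-loose unknot in [DLMW] can be converted in this way into any other diagram of that Legendrian.

### 4.3. Questions

The blow-ups are determined up to standard moves by their cobordism classes. Any diagrams of the standard sphere with the right Chern numbers will therefore do.

**Question 4.6.** Can one draw simple fronts for a set of blow-ups? In particular, what is the simplest surgery link in $S^5$ with $w=\pm2$ whose outcome is the standard sphere?

In Corollary 1.4, the intermediate diagrams may contain subcritical handles created by births.

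**Question 4.7.** Can these be avoided, so that the calculus involves only Legendrian links in the standard sphere?

Theorem 1.2 identifies the fundamental group of the Weinstein cobordism category with $\pi_0MTU(n)$.

**Question 4.8.** Is the classifying space of the topologized Weinstein cobordism category equivalent to $\Omega^{\infty-1}MTU(n)$? Is the fundamental group the same for Liouville cobordisms?
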